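# The h-principle for exact Lagrangians in Liouville domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lazarev proved that every formal Lagrangian with boundary in a Weinstein domain of dimension at least six can be made exact Lagrangian, and asked whether this holds in all Liouville domains. We characterize the Liouville domains with Weinstein topology in which it holds, and show that they form a strictly larger class than the Weinstein domains. We answer his question negatively in every even dimension at least six. From dimension ten on, the h-principle fails even for a cotangent fibre, for a formally standard Liouville structure on a cotangent bundle. The resulting Liouville manifolds are not symplectomorphic to any Weinstein manifold.

## 1. Introduction

Let $(W^{2n},\lambda)$ be a connected Liouville domain. A *Lagrangian* in $W$ means a compact embedded exact Lagrangian with Legendrian boundary.

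A *formal Lagrangian* is an embedding $f:(L^n,\partial L)\to(W,\partial W)$ together with a homotopy of monomorphisms $\Phi_t:TL\to TW$, covering $f$, from $df$ to a monomorphism with Lagrangian image. We allow $L$ to be disconnected, but every component must have non-empty boundary. A formal Lagrangian is *realizable* if it is isotopic through formal Lagrangians to a Lagrangian. We say that $W$ *satisfies the h-principle* if every formal Lagrangian in $W$ is realizable.

### Previous results

Let $n\ge3$. Eliashberg and Murphy [EM] proved an h-principle for Lagrangian caps with loose negative end. Eliashberg, Ganatra and Lazarev [EGL] proved that flexible Weinstein domains satisfy the h-principle. Lazarev [La, Theorem 1.1] extended this to all Weinstein domains, and his Lagrangians are regular. He asked whether the h-principle holds in general Liouville domains, where regularity is not defined [La, Question 2.3].

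A related problem asks whether every Liouville domain with the topology of a Weinstein domain is Weinstein, up to homotopy or up to symplectomorphism of completions; see [CE, EOY]. There are positive results after stabilization [EOY, BC]. The classical non-Weinstein examples [Ge, Mi, MNW] have disconnected boundary, so they do not have Weinstein topology. Their Floer theory in dimension four is studied in [CLMM].

To my knowledge, Lazarev's theorem is the best known result of its kind, and both problems were open.

### New results

If $W$ is Weinstein, then $(W,\partial W)$ is $(n-1)$-connected. Our first theorem assumes only this topological condition.

**Theorem A.** *Let $W^{2n}$, $n\ge 3$, be a Liouville domain with $(W,\partial W)$ $(n-1)$-connected. The following are equivalent.*

1. *$W$ satisfies the h-principle.*
2. *The $\mathbb Z[\pi_1W]$-module $\pi_n(W,\partial W)$ is generated by finitely many pairwise disjoint Lagrangian discs.*

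In a Weinstein domain the cocores give (2). So Theorem A contains the existence statement of Lazarev's theorem, with a different proof. It is strictly more general:

**Theorem B.** *For every $n\ge4$ there is a Liouville domain $W^{2n}$ as in Theorem A, with $\pi_n(W,\partial W)\cong\mathbb Z$, which satisfies the h-principle and is not Liouville homotopic to a Weinstein domain.*

Condition (2) cannot be dropped, and the answer to Lazarev's question is no:

**Theorem C.**

*(a) For every $n\ge5$ there are a closed oriented $n$-manifold $Q$ and a Liouville form $\lambda$ on $D^*Q$ with the following properties. The form $d\lambda$ is homotopic to the standard symplectic form through non-degenerate 2-forms. A connected, simply connected, spin formal Lagrangian $L$ is realizable if and only if $L\cdot Q=0$. The cotangent fibre is a formal Lagrangian that is not even homotopic, as a map of pairs, to a Lagrangian.*

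*(b) For every $n\ge3$ there are a Liouville domain $W^{2n}$ with connected boundary and a formal Lagrangian $S^1\times D^{n-1}\subset W$ that is not homotopic to a Lagrangian.*

**Corollary D.** *The completions of the domains in Theorem C(a) are not symplectomorphic to any Weinstein manifold, of finite or infinite type.*

The obstruction is the following. In certain product domains, a lift of any Lagrangian disc to a suitable finite cover is displaced from itself by a positive Hamiltonian. Its homology class therefore vanishes in symplectic cohomology.

I do not decide whether condition (2) of Theorem A can fail when $n=3$ or $4$.

### Conventions

We write $\omega=d\lambda$, $Z$ for the Liouville field, and $\psi^t$ for its flow on the completion $\widehat W$. The skeleton is $\operatorname{Sk}W=\bigcap_{t>0}\psi^{-t}(W)$. Hamiltonian fields satisfy $\iota_{X_H}\omega=-dH$.

Lagrangians are tangent to $Z$ near the boundary and are extended by the flow to $\widehat W$. Conversely, a properly embedded exact Lagrangian in $\widehat W$ that is tangent to $Z$ outside a compact set gives a Lagrangian in $W$, after applying $\psi^{-t}$ for large $t$. Corners of products are rounded.

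## 2. Proof of Theorem A

We use two known results.

**Flexible cobordisms** [EGL, Theorem 4.2(i) and Remark 4.3(ii)]. In a flexible Weinstein cobordism of dimension at least six, consider a formal Lagrangian cobordism each of whose components has non-empty positive boundary. It is formally isotopic to an exact Lagrangian cobordism with Legendrian boundary. If it is genuine near its negative boundary, the isotopy can be fixed there.

We need this only for a trivial cobordism, which is flexible because it has no handles. The definition in [EGL] also asks $\Phi_t$ to respect the boundary, but this can always be arranged. First deform $\Phi_t$ so that it sends the outward normal of $L$ to $Z$ for all $t$; one can keep $\Phi_1$ Lagrangian because $U(n)$ acts transitively on $S^{2n-1}$. Then project $\Phi_t(T\partial L)$ to $T\partial W$ along $Z$.

**Geometric connectivity** [Wa]. Let $X^{2n}$, $n\geq3$, be a compact manifold with $(X,\partial X)$ $(n-1)$-connected. Then $X$ has a handle decomposition with all indices at most $n$.

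In this section $W$ is as in Theorem A, $\pi=\pi_1W$, and tildes denote universal covers. By the Hurewicz theorem, $\pi_n(W,\partial W)=H_n(\widetilde W,\partial\widetilde W)$.

**Proposition 2.1.** *Let $D_1,\dots,D_k$, $k\ge0$, be disjoint Lagrangian discs, and let $\mathcal D\subset\pi_n(W,\partial W)$ be the submodule they generate. A formal Lagrangian $L$ is realizable in each of the following cases:*

*(a) $\mathcal D=\pi_n(W,\partial W)$;*

*(b) each component of $L$ is simply connected, and the fundamental class of its lift to $\widetilde W$ lies in $\mathcal D$.*

*Proof.* Using the Liouville flow, regard $L$ as a formal Lagrangian in $W^+=W\cup([0,1]\times\partial W)$. We will isotope it so that $L\cap W$ consists of parallel Lagrangian copies of the $D_i$.

**Step 1: parallel copies.** Let $D$ be one of the discs and $\widehat D$ its completion. Choose a diffeomorphism $y:\widehat D\to\mathbb R^n$ with $Zy_j=y_j$ on a neighbourhood of $\widehat D\setminus\operatorname{int}D$. Extend each $y_j$ to a function $H_j$ on $\widehat W$ with $ZH_j=H_j$ on a neighbourhood of $\widehat W\setminus \operatorname{int}W$. For small $x\in\mathbb R^n$, put
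$$D^x=W\cap\phi^1_{\sum x_jH_j}(\widehat D).$$
This is a Lagrangian disc. The $dy_j$ form a coframe of $D$, so the $X_{H_j}$ frame its normal bundle. Hence the $D^x$ are the slices of a tubular neighbourhood $D^n\times D$. Choose these tubes to be disjoint.

**Step 2: a handle decomposition.** Let $W_0$ be the closure of the complement of the tubes in $W$. Since $n\ge3$, both $W_0$ and $\partial W_0$ are connected with fundamental group $\pi$. By excision,
$$H_j(\widetilde W_0,\partial\widetilde W_0)=H_j(\widetilde W,\ \partial\widetilde W\cup\text{lifts of the }D_i).$$
This vanishes for $j\le n-1$ by the exact sequence of the triple. So $(W_0,\partial W_0)$ is $(n-1)$-connected.

Apply geometric connectivity to $W_0$, and add the tubes as $n$-handles. We obtain a smooth handle decomposition of $W$, with indices at most $n$, in which the $D_i$ are among the cocores of the $n$-handles.

**Step 3: a smooth isotopy.** Let $W^<$ be the union of the handles of index less than $n$. Its spine has codimension at least $n+1$, so $\pi_1(W^+\setminus W^<)=\pi$. Let $C$ be the free $\mathbb Z\pi$-module on the cocores of the $n$-handles, and let $C_D\subset C$ be spanned by the $D_i$.

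Enlarge the cocore of each $(n-1)$-handle slightly, to an $(n+1)$-disc whose boundary sphere $S$ misses $W^<$. The intersections of $S$ with the cores of the $n$-handles, counted with signs and elements of $\pi$, form a vector $v(S)\in C$. The dual handle decomposition gives
$$H_n(\widetilde W,\partial\widetilde W)=C/\langle v(S)\rangle,$$
where $S$ runs over these spheres.

By general position, isotope $L$ off $W^<$ and the enlarged discs, and make it transverse to the cores of the $n$-handles. For each component $L_0$, choose a base point with a local orientation, a path to the base point of $W$, and paths in $L_0$ to its intersection points with the cores. These choices define a vector $v(L_0)\in C$. In case (b) it represents the class of a lift of $L_0$. So in both cases
$$v(L_0)\in C_D+\langle v(S)\rangle .$$

Tubing $L_0$ to a sphere $S$ along a generic arc changes $L$ by an isotopy, because $S$ bounds a disc disjoint from $L$. By choosing the arc and its framing, we can add any $\pm g\,v(S)$, $g\in\pi$, to $v(L_0)$. Repeating this with successively smaller enlargements, we arrange that $v(L_0)\in C_D$ for every component.

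The intersections of $L_0$ with each core not dual to a $D_i$ now come in pairs with equal group elements and opposite signs. Since $n\geq3$, the Whitney trick in $W^+\setminus W^<$ removes them. The interiors of the Whitney discs generically miss $L$ and all the cores.

Near each remaining intersection point, straighten $L$ to agree with the slice through that point. Then expand a thin neighbourhood of each core to fill its handle. Now $L\cap W$ is a finite disjoint union of slices $D_i^x$, and we may take $L$ tangent to $Z$ near $\partial W$. The formal structure is carried along these isotopies.

**Step 4: the collar.** The space of formal Lagrangian structures at a point of $L$ is equivalent to the homotopy fibre of the map from $U(n)$ to the Stiefel manifold $V_n(\mathbb R^{2n})$. It is connected, because $U(n)$ is connected and $V_n(\mathbb R^{2n})$ is simply connected. So we can deform $\Phi_t$ to equal $df$ near the discs $L\cap W$.

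The rest of $L$ is a formal Lagrangian cobordism $L_1$ in $[0,1]\times\partial W$. It is genuine near its negative boundary. Each of its components has positive boundary, since removing discs does not disconnect a component of $L$. By [EGL], after lengthening the collar if necessary, $L_1$ can be made an exact Lagrangian relative to its negative boundary. Its union with the discs is exact because $H_1(L_1)\to H_1(L)$ is onto. ∎

*Proof of Theorem A.* Proposition 2.1(a) gives (2)⇒(1).

Conversely, take a handle decomposition of $W$ with indices at most $n$. The cocores of its $n$-handles are disjoint discs generating $\pi_n(W,\partial W)$. They are contractible, so their union has a formal Lagrangian structure. Realizing this union gives (2). ∎

## 3. A vanishing theorem

### 3.1. Facts from Floer theory

Fix a coefficient field $\mathbb F$. For a Liouville domain $X^{2n}$, let $c_X:H^*(X)\to SH^*(X)$ be the canonical unital map to symplectic cohomology. For a spin Lagrangian $L$, let $HW^*(L)$ be its wrapped Floer cohomology, a unital ring. These do not depend on which Liouville domain is used to present $\widehat X$. They are invariant under the identifications of completions induced by Liouville homotopies [CE, Proposition 11.8].

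**(F1)** [AS, Ri]. The group $HW^*(L)$ is the direct limit, over increasing slopes, of groups $HF^*(L;H)$ for Hamiltonians $H$ that are linear at infinity. The underlying complexes are generated by time-one chords from $L$ to $L$. The unit comes from arbitrarily small positive slope. Hence, if some such $H$ of positive slope has no chords, then $HW^*(L)=0$.

**(F2)** [GPS1, §5]; compare [Al]. The open–closed map $HW^*(L)\to SH^{*+n}(X)$ sends the unit to $\pm c_X(\mathrm{PD}[L])$, where $[L]\in H_n(X,\partial X)$.

To recall why, the image of the unit counts discs with boundary on $L$ and one interior output. These degenerate to a plane defining $c_X$ attached to a holomorphic disc on $L$, which is constant by exactness.

**(F3)** If no closed Reeb orbit on $\partial X$ is contractible in $X$, then $c_X$ is injective. Indeed, the Floer complex splits by free homotopy classes, and for the usual cofinal Hamiltonians its contractible summand is the Morse complex.

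**(F4)** [Oa, Theorem A]. The Künneth isomorphism identifies $c_{X\times X'}$ with $c_X\otimes c_{X'}$. So both injectivity of $c$ and non-vanishing of $SH^*$ pass to products.

**(F5)** [CDGG, Theorem 1.4]. If $X$ is Weinstein, the open–closed map from the Hochschild homology of the category of cocores to $SH^*(X)$ is an isomorphism. In particular, $SH^*(X)=0$ if every cocore has $HW^*=0$.

**(F6)** Let $\Sigma^4$ be the contractible Weinstein domain associated with Ramanujam's affine surface. Then $SH^*(\Sigma)\ne0$ [SS; Se, §5d]. This holds over every field, because the surface has log Kodaira dimension two [Zh, §5]. As $H^*(\Sigma)=\mathbb F$, the map $c_\Sigma$ is injective. Since Viterbo restriction is unital [Ri], any domain with $\Sigma$ as a Liouville subdomain also has $SH^*\ne0$.

### 3.2. Torus bundle domains

The following domains are due to Geiges, Mitsumatsu, and Massot–Niederkrüger–Wendl [Ge, Mi, MNW]. For $m\ge2$ put
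$$\Omega=\{(q,p)\in T^*\mathbb R^m: p_1,\dots,p_{m-1}>0\},\qquad \lambda=\sum p_i\,dq_i,\qquad \rho=p_1\cdots p_m.$$
Let $G$ be the group of maps $(q,p)\mapsto(uq+a,u^{-1}p)$, where $a\in\mathbb R^m$ and $u$ is a positive diagonal matrix of determinant one. It preserves $\lambda$ and $\rho$. The coordinates $(q,p_1,\dots,p_{m-1};\rho)$ identify $\Omega$ equivariantly with $G\times\mathbb R$.

Let $\mathcal O$ be the ring of integers of a totally real number field of degree $m$, and $\mathcal O^\times_+$ its group of totally positive units. By Dirichlet's unit theorem, the real embeddings make $\Gamma=\mathcal O\rtimes\mathcal O_+^\times$ a cocompact lattice in $G$. This group is finitely generated and linear, hence residually finite.

Put $M_m=\Gamma\backslash G$, a closed parallelizable manifold of dimension $2m-1$. The field $Z=\sum p_i\partial_{p_i}$ is complete and $Z\rho=m\rho$. Therefore
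$$V_m=\Gamma\backslash\{|\rho|\le1\}=M_m\times[-1,1]$$
is a Liouville domain with completion $\Gamma\backslash\Omega$ and skeleton $\{\rho=0\}$. We call $V_m$ and its connected finite covers *torus bundle domains*.

In $\Omega$, the characteristics of $\{\rho=\pm1\}$ are straight lines on which $p$ is constant. So no closed Reeb orbit is contractible. By (F3), $c_V$ is injective for every torus bundle domain $V$.

### 3.3. Displacement in a finite cover

Let $X$ be a Liouville domain and $E\to\widehat X$ a regular covering with residually finite deck group $\Gamma$. Call $A\subset E$ *conical* if it is the union of a compact set and the forward Liouville orbit of a compact set disjoint from the preimage of $\operatorname{Sk}X$.

Let $r$ be the retraction of $E$ onto the preimage of $X$ along Liouville rays. It is equivariant, and $r(A)$ is compact when $A$ is conical.

**Lemma 3.1.** *Let $A$ be conical and let $N$ be a compact neighbourhood of $r(A)$ in the preimage of $X$. There is a finite-index normal subgroup $\Gamma'\subset\Gamma$ such that $r^{-1}(N)$ embeds properly in $E/\Gamma'$. The same holds for all finite-index subgroups of $\Gamma'$.*

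*Proof.* Only finitely many $\gamma\ne1$ satisfy $\gamma N\cap N\ne\emptyset$. By residual finiteness, choose $\Gamma'$ to contain none of them. ∎

**Theorem 3.2.** *Let $V$ be a torus bundle domain and $F$ any Liouville domain. Let $L\subset V\times F$ be a connected spin Lagrangian such that $\pi_1L\to\pi_1V$ is trivial. Then there is a finite regular cover $V'\to V$ such that every lift $L'\subset V'\times F$ has $HW^*(L')=0$. The same holds for any finite regular cover of $V$ that covers $V'$.*

*Proof.* Lift the completion of $L$ to a conical set $\widetilde L\subset E=\Omega\times\widehat F$. Let $\tau_t$ be the translation $q_1\mapsto q_1+t$ of $E$. It has three properties:

- it is the Hamiltonian flow of $p_1$, which is **positive** and satisfies $Zp_1=p_1$;
- it commutes with the Liouville flow;
- it preserves the preimage $\{\rho=0\}\times\operatorname{Sk}F$ of the skeleton.

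The function $q_1$ is invariant under the Liouville flow, so it is bounded on $\widetilde L$. Hence there is $T>0$ such that
$$\tau_t(\widetilde L)\cap\widetilde L=\emptyset\qquad\text{for all }t\ge T.$$
By the last two properties, the set $A=\bigcup_{0\le t\le T+1}\tau_t(\widetilde L)$ is conical. Lemma 3.1 gives a finite regular cover $X'=V'\times F$ in whose completion the neighbourhood $r^{-1}(N)$ of $A$ embeds. Let $L'$ be the image of $\widetilde L$.

Choose a smooth function $\chi:E\to[0,1]$ that equals $1$ near $A$, is supported in the interior of $r^{-1}(N)$, and is $Z$-invariant outside a compact set. Regard $\chi$ and $\chi p_1$ as functions on $\widehat X'$, extended by zero. Choose a positive function $R$ on $\widehat X'$ with $ZR=R$ outside a compact set, and put
$$H=\chi p_1+(1-\chi)R .$$
Then $H>0$, and $ZH=H$ outside a compact set. For large $b$, the set $\{H\le b\}$ is therefore a Liouville domain with completion $\widehat X'$. With respect to this domain, $H$ is linear at infinity with positive slope.

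Near $A$ the flow of $H$ is $\tau_t$. Since $A$ embeds,
$$\phi_H^a(L')\cap L'=\emptyset\qquad\text{for all }a\in[T,T+1].$$
Choose such an $a$ for which the slope of $aH$ is not the period of a closed Reeb orbit. Then $aH$ has no time-one chords from $L'$ to itself, so $HW^*(L')=0$ by (F1).

All other lifts are deck translates of $L'$. The argument applies unchanged to further covers. ∎

**Corollary 3.3.** *In Theorem 3.2, if $c_F$ is injective, then $[L]=0$ in $H_n(V\times F,\partial(V\times F);\mathbb F)$.*

*Proof.* By (F2), $c_{V'\times F}(\mathrm{PD}[L'])=0$. The map $c_{V'\times F}$ is injective by (F4), so $[L']=0$. The class $[L]$ is the pushforward of $[L']$. ∎

**Corollary 3.4.** *If $V$ is a torus bundle domain and $SH^*(F;\mathbb Z/2)\ne0$, then $V\times F$ is not Liouville homotopic to a Weinstein domain.*

*Proof.* Suppose it is. The cocores give finitely many Lagrangian discs in $V\times F$. Choose one finite regular cover $V'$ for which Theorem 3.2 applies to all of them.

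The Liouville homotopy and the Weinstein structure lift to $V'\times F$. The cocores upstairs are the lifts of those downstairs, so they all have $HW^*=0$. By (F5), $SH^*(V'\times F)=0$. This contradicts (F4). ∎

## 4. Proof of Theorem C

**Part (a).** Put
$$W=V_3\times\Sigma\times D^*T^{n-5},\qquad Q=M_3\times T^{n-5}.$$
We first identify $W$ with $D^*Q$, smoothly and almost symplectically. By taking products, it suffices to treat $n=5$.

In that case $W=M_3\times P$, where $P=[-1,1]\times\Sigma$. The 5-manifold $P$ is contractible and has handles of index at most two, so $\partial P$ is simply connected. Let $B\subset \operatorname{int}P$ be a ball. Then $P\setminus\operatorname{int}B$ is a simply connected h-cobordism. Its product with $M_3$ is a ten-dimensional h-cobordism, with zero Whitehead torsion by the product formula. By the s-cobordism theorem, $W$ is $M_3\times B$ together with a collar. A left-invariant framing of $M_3$ identifies $M_3\times B$ with $D^*M_3$, and we choose this identification to preserve orientation.

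Along the zero section, both $d\lambda$ and the standard symplectic form have constant coefficients in the product framing. For $d\lambda$, this is because $G$ preserves $\lambda$. The non-degenerate 2-forms on $\mathbb R^{10}$ inducing a given orientation form a connected space. So the two forms are homotopic through non-degenerate forms along the zero section, and hence on $D^*M_3$.

Now let $n\geq 5$ and $\mathbb F=\mathbb Q$. For $F=\Sigma\times D^*T^{n-5}$, the map $c_F$ is injective by (F3), (F4) and (F6). By Corollary 3.3, every connected, simply connected, spin Lagrangian $L\subset W$ satisfies $L\cdot Q=0$.

The intersection number is a homotopy invariant of maps of pairs. The cotangent fibre has intersection number $\pm1$, and it is a formal Lagrangian because it is contractible. So it is not homotopic to a Lagrangian.

Conversely, $W\cong Q\times D^n$. Thus $(W,\partial W)$ is $(n-1)$-connected, and intersection with $Q$ is an isomorphism $\pi_n(W,\partial W)\to\mathbb Z$. A connected, simply connected formal Lagrangian with $L\cdot Q=0$ is therefore realizable, by Proposition 2.1(b) with $k=0$.

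**Part (b).** Put
$$W=V_2\times D^*T^{n-2}\cong M_2\times S^1\times T^{n-3}\times D^{n-1}.$$
Its boundary is connected since $n\ge3$. Let
$$L=\{\mathrm{pt}\}\times S^1\times\{\mathrm{pt}\}\times D^{n-1}.$$
The real bundle $TL$ and the complex bundle $TW|_L$ are trivial, so there is a Lagrangian monomorphism $TL\to TW$. It is homotopic to the inclusion because $L\simeq S^1$ and $V_n(\mathbb R^{2n})$ is simply connected. So $L$ is a formal Lagrangian.

The manifold $L$ is spin, and $\pi_1L\to\pi_1V_2$ is trivial. Moreover $[L]\ne0$, because $L$ meets $M_2\times\{\mathrm{pt}\}\times T^{n-3}\times\{0\}$ transversely in one point. These properties are homotopy invariant. As $c_{D^*T^{n-2}}$ is injective by (F3), Corollary 3.3 shows that no Lagrangian is homotopic to $L$. ∎

## 5. Proof of Theorem B

We use the standard Legendrian unknot in $J^1\mathbb R^k$. Its front consists of the graphs of two functions $\pm g$ over a disc, meeting in a cusp along the boundary. It has a Lagrangian disc filling in the symplectization, which is the union of a compact set and a positive cylindrical end (see [BST]). Contactomorphisms lift to symplectizations and carry fillings to fillings.

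**The domain.** Attach a Weinstein 1-handle to $\Sigma$ at two boundary points lying in the unstable manifold of the same minimum. Call the result $F_1$, and let $x_0$ be the new critical point. The stable manifold of $x_0$, together with that minimum, is a flow-invariant circle $\ell\subset\operatorname{Sk}F_1$. The inclusion $\ell\subset F_1$ is a homotopy equivalence. Near $x_0$, the skeleton is a smooth arc of $\ell$.

Put $F=F_1\times D^*T^{n-4}$. We will take $W=V'\times F$ for a suitable finite cover $V'=M'\times[-1,1]$ of $V_2$. By (F3), (F4) and (F6), $SH^*(F)\ne0$. So, by Corollary 3.4, no such $W$ is Liouville homotopic to a Weinstein domain.

**Its topology.** Write $W=M'\times T^{n-4}\times P$, where $P=F_1\times D^{n-3}$. The manifold $P$ has dimension $n+1\ge5$ and handles of index at most two. So $\pi_1\partial P=\pi_1P=\mathbb Z$. Poincaré duality gives
$$H_j(\widetilde P,\partial\widetilde P)\cong H^{n+1-j}(S^1;\mathbb Z[\pi_1S^1]).$$
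This group is $\mathbb Z$ for $j=n$ and zero otherwise. Thus $(W,\partial W)$ is $(n-1)$-connected and $\pi_n(W,\partial W)\cong\mathbb Z$. The isomorphism is the intersection number with
$$Q'=M'\times\ell\times T^{n-4}.$$
By Theorem A, it remains to find one Lagrangian disc with intersection number $\pm1$.

**The disc.** Since $Zp_1=p_1$, the cover $\Omega\times\widehat F$ is the symplectization $\mathbb R\times Y$ of $Y^{2n-1}=\{p_1=1\}$. The preimages of the skeleton and of $Q'$ are $\mathbb R\times K$ and $\mathbb R\times K_0$, where
$$K=\mathbb R^2_q\times\operatorname{Sk}F,\qquad K_0=\mathbb R_q^2\times\ell\times T^{n-4}.$$
Take a small Darboux ball $U\subset Y$ around a point of $K_0$ lying over $x_0$. In $U$, the set $K=K_0$ is a smooth submanifold of dimension $n-1$.

Start with a small standard unknot whose disc filling lies over $U\setminus K$. Choose a compactly supported contact isotopy of $U$ that moves a point of the unknot transversely across $K$. After a generic perturbation, the $n$-dimensional trace of the unknot meets $K$ transversely, in finitely many points and at distinct times. Stop just after the first crossing.

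We obtain a Legendrian sphere in $U\setminus K$ with a disc filling $\Delta\subset\mathbb R\times U$. The single crossing changes the intersection number of the filling with $\mathbb R\times K_0$ from $0$ to $\pm1$.

Since the Legendrian misses $K$, the disc $\Delta$ is conical. By Lemma 3.1 it embeds in $\widehat V'\times\widehat F$ for some finite cover $V'$. Its image is a Lagrangian disc with intersection number $\pm1$ with $Q'$. ∎

## 6. Proof of Corollary D

Let $(W,\lambda)$ and $Q$ be as in §4(a). A symplectomorphism need not respect conical ends, so Theorem C does not apply directly to the image of a cocore. We instead produce a Lagrangian disc in the product of $W$ with an annulus. The construction is modelled on the linking discs of [GPS2] and on Mather's trick of multiplying by a circle.

Suppose that $\widehat W$ has a Weinstein structure with Liouville form $\lambda'$, where $d\lambda'=d\lambda$, and with complete Liouville flow $\psi'^{\,t}$.

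We may assume that $\lambda'=\lambda+df$, as in [CE, Lemma 11.2]. Indeed, represent $[\lambda'-\lambda]$ by a closed form that on the end is pulled back from $\partial W$. Its $\omega$-dual vector field is complete, and its flow removes this cohomology class.

Choose a Weinstein sublevel set $X$ containing $W$ in its interior. After a small exact perturbation, the cocores of $X$ are properly embedded discs generating $H_n(X,\partial X)$. Since $[Q]\ne0$ in $H_n(X;\mathbb Q)$, some cocore $D$ has $D\cdot Q\ne0$. Extend $D$ slightly beyond $X$ by the flow, to an open disc $D^+$ on which $\lambda'$ vanishes.

**A linking unknot.** Consider $Y=\widehat W\times\mathbb R$ with the contact form
$$\alpha=dz+\lambda=dz'+\lambda',\qquad z'=z-f.$$
The Legendrian $D^+\times\{z'=0\}$ has a contractible neighbourhood $U$ that is strictly contactomorphic to a neighbourhood of the zero section of $J^1D^+$.

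Take the standard unknot $\Lambda$ with front $\pm\varepsilon g$, where $g=1$ near $D$. For small $\varepsilon$, rescaling in $J^1D^+$ shows that $\Lambda$ lies in $U$ and has a disc filling in $\mathbb R\times U$. It also bounds the chain $B\subset U$ swept out by the 1-jets of $a\varepsilon g$ for $|a|\le1$. For small $\varepsilon$,
$$B\cap(X\times\mathbb R)=D\times\{|z'|\le\varepsilon\},\qquad \Lambda\cap(X\times\mathbb R)=D\times\{z'=\pm\varepsilon\}.$$
Since $U$ is contractible, the projection of the filling to $Y$ is homologous to $B$ relative to $\Lambda$.

The maps $\delta_t(x,z')=(\psi'^{\,-t}x,e^{-t}z')$ are contactomorphisms of $Y$. For large $t$, the map $\delta_t$ sends the compact set $W\times\{z=0\}$ into $X\times\{|z'|<\varepsilon\}$, which misses $\Lambda$. The cycle $\delta_t(Q\times\{z=0\})$ has intersection number $\pm D\cdot Q$ with $B$.

Applying $\delta_t^{-1}$, we obtain a Legendrian sphere disjoint from $W\times\{z=0\}$. It has a disc filling $\Delta\subset\mathbb R\times Y$ with
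$$\Delta\cdot(\mathbb R\times Q\times\{z=0\})\ne0 .$$

**Passing to an annulus.** Give $J=\{(\theta,\eta)\in\mathbb R/\mathbb Z\times[-1,1]\}$ the Liouville form $\eta\,d\theta-d\eta$. Its Liouville field is $\partial_\theta+\eta\partial_\eta$, and its skeleton is $\{\eta=0\}$. The diffeomorphism
$$\mathbb R\times Y\to\widehat W\times\mathbb R^2,\qquad (s,x,z)\mapsto(\psi^sx,\ \theta=s,\ \eta=-e^sz)$$
pulls $\lambda+\eta\,d\theta-d\eta$ back to $e^s\alpha$. It therefore identifies the symplectization of $Y$ with an infinite cyclic cover of $\widehat W\times\widehat J$.

The preimage of the skeleton is $\mathbb R\times\operatorname{Sk}W\times\{z=0\}$, so $\Delta$ is conical. By Lemma 3.1, it gives a Lagrangian disc in $W\times J'$ for some finite cover $J'$ of $J$. This disc has non-zero intersection number with $Q\times S^1$; here we take $Q\subset W$ to lie over a critical point of $\Sigma$, so that it is invariant under $\psi^s$.

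But $W\times J'=V_3\times F$ with $F=\Sigma\times D^*T^{n-5}\times J'$, and $c_F$ is injective by (F3), (F4) and (F6). This contradicts Corollary 3.3 over $\mathbb Q$. ∎
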